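\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Open set condition and periodic tilings by integral self-affine tiles
\footnotetext{Math Subject Classifications. 28A80, 52C22, 37B52.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an $n\times n$ expanding integer matrix and let $\D\subset\Z^n$ have $|\det A|$ elements. If the maps $A^{-1}(x+d)$, $d\in\D$, satisfy the open set condition, their attractor is called an integral self-affine tile. Lagarias and Wang proved that such a tile has a lattice tiling when $\D$ is a standard digit set. We prove that every integral self-affine tile has a periodic tiling, in every dimension and for every digit set. Thus the periodic tiling conjecture, which is false in general, holds for this class. We also show that the open set condition is equivalent to the stabilization of the decreasing sets $\D+A\D+\dots+A^{M-1}\D+A^M\Z^n$. As a consequence, if $|\det A|$ is prime then every tile digit set is standard, with no further hypothesis on $A$ or $\D$.
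\end{abstract}

\section{Introduction}

\begin{definition}
An \emph{integral pair} $(A,\D)$ consists of a matrix $A\in M_n(\Z)$ whose eigenvalues all have modulus greater than $1$, and a set $\D\subset\Z^n$ with $\#\D=q:=|\det A|$. We write $K=K(A,\D)$ for the attractor of the IFS $\{A^{-1}(x+d)\}_{d\in\D}$, so that $AK=K+\D$. If the Lebesgue measure $|K|$ is positive, then $K$ is an \emph{integral self-affine tile} and $\D$ is a \emph{tile digit set}.
\end{definition}

\begin{definition}
A set $\J\subset\Z^n$ is a \emph{tiling set} for $K$ if $\sum_{p\in\J}\one_K(x-p)=1$ for almost every $x\in\R^n$. A set, or a function on $\Z^n$, is \emph{periodic} if it is invariant under a subgroup of $\Z^n$ of finite index.
\end{definition}

Fu, Gabardo and Qiu \cite{FGQ}, completing work of He and Lau \cite{HL}, showed that the open set condition (OSC) for a self-affine IFS with one linear part is equivalent to positivity of a pseudo Hausdorff measure. In the critical case $\#\D=q$, the OSC says that $|K|>0$, and $K$ then tiles $\R^n$ by translations \cite{LW1}. This paper determines how regular such a tiling can be made.

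Suppose that $0\in\D$, and let $\Z[A,\D]$ be the smallest $A$-invariant subgroup of $\Z^n$ containing $\D$. The digit set is \emph{standard} if this group has rank $n$ and $\D$ is a complete set of residues of $\Z[A,\D]$ modulo $A\Z[A,\D]$. After work of Gr\"ochenig and Haas \cite{GH}, Lagarias and Wang \cite{LW3} proved that every standard digit set gives a tile with a lattice tiling. This fails for nonstandard digit sets. For instance, $A=4$ and $\D=\{0,1,8,9\}$ give $K=[0,1]\cup[2,3]$, which has no lattice tiling, although $\{0,1\}+4\Z$ is a tiling set.

The question that remains is whether a periodic tiling always exists. This is the periodic tiling conjecture \cite{LW4} for integral self-affine tiles. The general conjecture is true on the line \cite{LW4} and in $\Z^2$ \cite{B}, but Greenfeld and Tao \cite{GT2} disproved it in high dimensions. Their example forces a hierarchical structure on all tilings, and self-affine tiles have a hierarchy built in. Our main result is that they nevertheless provide no counterexample.

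\begin{theorem}\label{main}
Every integral self-affine tile in $\R^n$ has a periodic tiling set $\J\subset\Z^n$.
\end{theorem}

For $M\ge0$ put
$$
\D_M=\Big\{\sum_{j=0}^{M-1}A^jd_j:\ d_j\in\D\Big\},\qquad P_M=\D_M+A^M\Z^n .
$$
Then $P_0=\Z^n$ and $P_{M+1}=AP_M+\D\subset P_M$. The first step towards Theorem \ref{main} is an arithmetic form of the OSC. The sign $\oplus$ denotes a sum in which all representations are unique.

\begin{theorem}\label{equiv}
For an integral pair $(A,\D)$ the following are equivalent.
\begin{enumerate}[(i)]
\item The OSC holds, that is, $K$ is a tile.
\item $P_M=P_{M+1}$ for some $M\ge0$.
\item There is a non-empty periodic set $P\subset\Z^n$ with $P=AP\oplus\D$.
\end{enumerate}
\end{theorem}

Complete sets of residues modulo $A\Z^n$ are the case $M=0$. For $n=1$, finiteness statements of this kind are known; see Kenyon \cite{K}, Protasov \cite{P}, Lau and Rao \cite{LR}, and Lai, Lau and Rao \cite{LLR}. There one can use the fact that a trigonometric polynomial has finitely many zeros, which is no longer true for $n\ge2$.

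The same argument classifies the tile digit sets of prime determinant.

\begin{theorem}\label{prime}
Let $(A,\D)$ be an integral pair with $0\in\D$ and $q$ prime. Then $\D$ is a tile digit set if and only if it is standard.
\end{theorem}

This was proved by Kenyon \cite{K} for $n=1$, by Lagarias and Wang \cite{LW2} when $q\Z^n\not\subset A^2\Z^n$, and by He and Lau \cite{HL1} when $\D$ spans $\R^n$. To our knowledge the general case was open.

The translates $K+p$, $p\in P$, cover almost every point the same number $c$ of times. This number can exceed $1$: the example
$$
A=\begin{pmatrix}2&1\\0&2\end{pmatrix},\qquad \D=\{0,3\}\times\{0,1\}
$$
from \cite{LW1} has $P=\Z^2$ and $c=3$. Theorem \ref{main} follows from Theorem \ref{equiv} and the next result.

\begin{theorem}\label{split}
Every set $P$ as in Theorem \ref{equiv}(iii) is a finite disjoint union of periodic tiling sets for $K$.
\end{theorem}

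The proof of Theorem \ref{split} has three parts. First we colour $P$ with $c$ colours so that each colour class is a self-replicating tiling set, which need not be periodic. Next we split the functions of the colour into components, each periodic along an $A$-invariant subspace $W$, and show that this component may be modified independently on each coset of $W$. Finally, these modifications produce a family of tilings parametrized by a coset of a group shift. A theorem of Kitchens and Schmidt \cite{KS} supplies a periodic member.

Several ideas come from earlier work. Invariant subspaces account for multiple coverings in \cite{LW3}, which relies on \cite{CCR}. The number $c$ is an analogue of the coincidence rank of Barge and Kwapisz \cite{BK}. The use of the dilation lemma to locate the spectrum of a tiling is due to Bhattacharya \cite{B}; see also \cite{GT1}. Our results apply, after an affine change of coordinates, whenever $\D$ lies in a translate of an $A$-invariant lattice. We do not treat real digit sets without this property.

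Section 2 contains the known results that we need. Theorems \ref{equiv} and \ref{prime} are proved in Section 3. The colouring is constructed in Section 4 and decomposed in Section 5. Section 6 proves Theorems \ref{split} and \ref{main}.

\section{Preliminaries}

We write $e(t)=e^{2\pi it}$, $\T^n=\R^n/\Z^n$ and $B=A^{t}$. For a subgroup $\Lambda\subset\Z^n$, its annihilator in $\T^n$ is $\Lambda^\perp$. The following is \cite[Theorem 1.1]{LW1} for integral pairs, together with \cite[Theorem 4.4]{HL}.

\begin{theorem}[\cite{LW1,HL}]\label{LW}
For an integral pair, the following are equivalent: the OSC holds; $|K|>0$; $K$ is the closure of its interior and $|\partial K|=0$; $\#\D_M=q^M$ for all $M$.
\end{theorem}

Let $K$ be a tile, and let
$$
\mathcal R=\R^n\setminus(\partial K+\Z^n).
$$
This set is open, $\Z^n$-invariant and of full measure. Since $A\,\partial K\subset\partial K+\D$, we have $A^{-1}\mathcal R\subset\mathcal R$. The finite set
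$$
E_x=\{v\in\Z^n:\ x+v\in K\}
$$
is a locally constant function of $x\in\mathcal R$. For a function $f$ on $\Z^n$ and $w\in\Z^n$ we have $\sum_p f(p)\one_K(x+w-p)=(\one_{E_x}*f)(w)$. Therefore
\begin{equation}\label{discrete}
\J\subset\Z^n\text{ is a tiling set}\iff \one_{E_x}*\one_\J=1\ \text{ for all }x\in\mathcal R .
\end{equation}

The next statement is the dilation lemma, which goes back to Tijdeman \cite{T}.

\begin{lemma}\label{dilation}
Let $E\subset\Z^n$ be finite and $\one_E*\one_\J=1$. Then $\one_{rE}*\one_\J=1$ for every positive integer $r\equiv1\pmod{(\#E)!}$.
\end{lemma}

\begin{proof}
All prime factors of $r$ exceed $\#E$, so by induction it suffices to treat a prime $\ell>\#E$ in place of $r$. The $\ell$-fold convolution of $\one_E$ is congruent to $\one_{\ell E}$ modulo $\ell$. Hence $\one_{\ell E}*\one_\J\equiv(\#E)^{\ell-1}\equiv1\pmod\ell$. The left side takes values in $\{0,\dots,\#E\}$, so it equals $1$.
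\end{proof}

\begin{theorem}[\cite{KS}]\label{KS}
Let $G$ be a finite group, not necessarily abelian. In every closed shift-invariant subgroup of $G^{\Z^n}$, the periodic points are dense.
\end{theorem}

We need this for cosets.

\begin{lemma}\label{coset}
Let $G$ be a finite group, $Y$ a closed subgroup of $G^{\Z^n}$, and $\phi\in G^{\Z^n}$. If $Z=Y\phi$ is invariant under the shifts by a subgroup $\Gamma\subset\Z^n$ of finite index, then $Z$ contains a periodic point.
\end{lemma}

\begin{proof}
Grouping the coordinates into translates of a fundamental domain of $\Gamma$ replaces $G$ by a finite power of $G$. So we may assume that $\Gamma=\Z^n$. The groups $Y=ZZ^{-1}$ and $Y'=Z^{-1}Z$ are closed and shift-invariant, and $YZ=ZY'=Z$.

Let $\widetilde G=(G\times G)\rtimes\{1,s\}$, where $s$ exchanges the two factors, and consider
$$
X=(Y\times Y')\ \cup\ (Z\times Z^{-1})s\ \subset\ \widetilde G^{\Z^n}.
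$$
The identities above show that $X$ is closed under multiplication. For example,
$$
(z_1,z_2^{-1})s\,(z_3,z_4^{-1})s=(z_1z_4^{-1},z_2^{-1}z_3)\in Y\times Y'.
$$
As $\widetilde G$ has finite exponent, $X$ is a subgroup. It is closed and shift-invariant, and $(Z\times Z^{-1})s$ is a non-empty open subset of it. By Theorem \ref{KS} this subset contains a periodic point $(z_1,z_2^{-1})s$. Then $z_1\in Z$ is periodic.
\end{proof}

\section{Proofs of Theorems \ref{equiv} and \ref{prime}}

Let $m(\xi)=q^{-1}\sum_{d\in\D}e(-\langle\xi,d\rangle)$. If $\xi\in\T^n$ satisfies $B^M\xi=0$ for some $M$, put
$$
a(\xi)=\prod_{j\ge0}m(B^j\xi)=\prod_{j=0}^{M-1}m(B^j\xi).
$$
Let $\Sigma$ be the set of such $\xi$ with $a(\xi)\ne0$. Since $a(\xi)=m(\xi)a(B\xi)$, we have $B\Sigma\subset\Sigma$.

\begin{lemma}\label{finite}
If $K$ is a tile, then $\Sigma$ is finite.
\end{lemma}

\begin{proof}
Comparing measures in $AK=K+\D$ shows that the sets $K+d$ are disjoint up to null sets. Hence
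\begin{equation}\label{refine}
\widehat{\one_K}(B\xi)=m(\xi)\,\widehat{\one_K}(\xi),\qquad \xi\in\R^n .
\end{equation}
For $l\in\Z^n\setminus\{0\}$ this gives $\widehat{\one_K}(l)=\widehat{\one_K}(B^kl)$ for all $k$. So $\widehat{\one_K}(l)=0$ by the Riemann--Lebesgue lemma.

Apply Parseval's identity to the function $x\mapsto\sum_{v\in\Z^n}\one_K(x+v)e(-\langle\xi,x+v\rangle)$ on $\T^n$. We obtain, for every $\xi$,
$$
\theta(\xi):=\sum_{l\in\Z^n}|\widehat{\one_K}(\xi+l)|^2=\sum_{v\in\Z^n}|K\cap(K+v)|\,e(\langle\xi,v\rangle).
$$
Thus $\theta$ is a real trigonometric polynomial with $\theta(0)>0$.

Let $\xi\in\Sigma\setminus\{0\}$, with $B^M\xi=0$. Every lift $\tilde\xi\in\R^n$ of $\xi$ satisfies $B^M\tilde\xi\in\Z^n\setminus\{0\}$. By (\ref{refine}),
$$
0=\widehat{\one_K}(B^M\tilde\xi)=a(\xi)\,\widehat{\one_K}(\tilde\xi).
$$
Therefore $\theta(\xi)=0$. It follows that $\Sigma$ is contained in
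$$
V=\{\xi\in\T^n:\ \text{for every }j\ge0,\ \ \theta(B^j\xi)=0\ \text{ or }\ B^j\xi=0\}.
$$
We have $BV\subset V$, and $0$ is an isolated point of $V$.

The set $V$ is the common zero set of a family of trigonometric polynomials. By the Hilbert basis theorem it is a real algebraic subset of $\T^n\subset\R^{2n}$, so it has finitely many connected components \cite{W}. Let $V_0$ be a component that contains a point $\xi\in\Sigma$, with $B^M\xi=0$. Then $B^MV_0$ is a connected subset of $V$ containing $0$, so $B^MV_0=\{0\}$. Thus $V_0$ is finite and connected, and $V_0=\{\xi\}$. Hence $\#\Sigma$ is at most the number of components of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
(i)$\Rightarrow$(ii). Let $g_M(v)$ be the number of $(d_0,\dots,d_{M-1})\in\D^M$ with $\sum_jA^jd_j\equiv v$ modulo $A^M\Z^n$. The support of $g_M$ is $P_M$. Fourier expansion on $\Z^n/A^M\Z^n$ gives
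\begin{equation}\label{gM}
g_M(v)=\sum_{\xi\in\Sigma,\ B^M\xi=0}a(\xi)\,e(\langle\xi,v\rangle).
\end{equation}
By Lemma \ref{finite}, the right side does not depend on $M$ once $M$ is large.

(ii)$\Rightarrow$(iii). The set $P=P_M$ is periodic and $P=AP+\D$. Each of the $q$ periodic sets $AP+d$ has $1/q$ times the density of $P$. Two periodic sets that meet have an intersection of positive density, so these sets are disjoint.

(iii)$\Rightarrow$(i). By iteration, the $q^M$ sets $A^MP+\sum_{j<M}A^jd_j$ are disjoint. So $\#\D_M=q^M$ for all $M$, and Theorem \ref{LW} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
In either direction $\Z[A,\D]$ has rank $n$; for a tile this holds because $K$ lies in its real span. After a change of basis we may assume that $\Z[A,\D]=\Z^n$. If $\D$ is standard, then $P_1=P_0$ and $K$ is a tile.

Conversely, let $K$ be a tile. If $\Sigma=\{0\}$, then $g_1=1$ by (\ref{gM}), so $\D$ is standard. Suppose that $\Sigma\neq\{0\}$. By Lemma \ref{finite} we can choose $\xi\in\Sigma$ for which the least $M$ with $B^M\xi=0$ is as large as possible. Then $\xi\ne0$, and no preimage of $\xi$ under $B$ belongs to $\Sigma$. These preimages are $\zeta+j\eta$, $0\le j<q$, where $\eta$ generates the kernel of $B$ on $\T^n$. Hence $m(\zeta+j\eta)=0$ for every $j$.

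The points $\zeta+j\eta$ have order a power of the prime $q$. Consider a vanishing sum of $q$ roots of unity whose orders divide $q^k$. The cyclotomic polynomial $\sum_{i<q}z^{iq^{k-1}}$ divides the corresponding polynomial, so the terms form a rotated copy of the $q$-th roots of unity. Since $0\in\D$, it follows that for every $j$ the map
$$
d\mapsto\langle\zeta+j\eta,d\rangle
$$
is a bijection from $\D$ onto $q^{-1}\Z/\Z$.

If some $d\in\D$ had $\langle\eta,d\rangle\ne0$, then one of these maps would send both $d$ and $0$ to $0$, which is impossible. Thus $\eta$ annihilates $\D$, that is, $\D\subset A\Z^n$. This contradicts $\Z[A,\D]=\Z^n$.
\end{proof}

\section{The self-replicating colouring of $P$}

From now on $P=AP\oplus\D$ is non-empty and periodic, so $K$ is a tile. Fix $N$ such that $P$ is invariant under $\Gamma=N\Z^n$. Note that $A\Gamma\subset\Gamma$. Define $\tau:P\to P$ by $\tau(Ap+d)=p$. Then
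\begin{equation}\label{tau}
\tau^k(p+A^k\gamma)=\tau^k(p)+\gamma,\qquad p\in P,\ \gamma\in\Gamma,\ k\ge0 .
\end{equation}
For $x\in\R^n$ let $F_x=\{p\in P:x\in K+p\}$. This set is locally constant on $\mathcal R$, and $F_{x+\gamma}=F_x+\gamma$ for $\gamma\in\Gamma$. From $AK=K+\D$ we get
\begin{equation}\label{fibres}
\tau(F_{Ax})=F_x,\qquad x\in\R^n .
\end{equation}
In particular $\#F_x\le\#F_{Ax}$. The map $x\mapsto Ax$ preserves Haar measure on $\R^n/\Gamma$ and is ergodic. Hence $\#F_x$ is almost everywhere equal to a constant $c\ge1$, and so $\#F_x=c$ for all $x\in\mathcal R$. When $Ax\in\mathcal R$, the map $\tau:F_{Ax}\to F_x$ is therefore a bijection.

We now normalize the pair. For large $k$ there is $\gamma\in\Gamma$ such that $x_*=(A^k-I)^{-1}\gamma\in\mathcal R$. Replacing $(A,\D,K)$ by $(A^k,\D_k-\gamma,K-x_*)$ preserves the identity $P=AP\oplus\D$ and the tiling sets. So we may assume that $0\in\mathcal R$. Then $\tau$ permutes $F_0$. Passing to a further iterate $(A^j,\D_j)$, we may assume that
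$$
0\in\mathcal R,\qquad \tau\text{ fixes every point of }C:=F_0 .
$$
The $c$ elements of $C$ will be called \emph{colours}.

If $p\in F_x$, then $\tau^kp\in F_{A^{-k}x}=C$ for large $k$. So we can define
$$
\chi:P\to C,\qquad \chi(p)=\lim_{k\to\infty}\tau^kp,\qquad \J_i=\chi^{-1}(i).
$$
Clearly $\chi\circ\tau=\chi$. For $x\in\mathcal R$, the map $\chi:F_x\to C$ is a bijection. Hence \emph{each $\J_i$ is a tiling set}.

For $x\in\mathcal R$ and $\gamma\in\Gamma$, define a permutation $\omega_\gamma(x)$ of $C$ by
\begin{equation}\label{omega}
\omega_\gamma(x)\,\chi(p)=\chi(p+\gamma),\qquad p\in F_x .
\end{equation}
These permutations satisfy
\begin{equation}\label{cocycle}
\omega_{\gamma+\gamma'}(x)=\omega_{\gamma'}(x+\gamma)\,\omega_\gamma(x).
\end{equation}

Let $S\subset\Z^n$ be finite with $0\in S$, and let $k\ge0$. The \emph{$(S,k)$-type} of $v\in\Z^n$ consists of the class of $v$ modulo $A^k\Gamma$, together with the colours $\chi(v+s)$ for those $s\in S$ with $v+s\in P$. There are finitely many such types.

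\begin{lemma}\label{return}
Given $S$, $k$ and $p_0\in P$, there is $l\ge1$ with the following property. For every $p\in P$ with $\chi(p)=\chi(p_0)$, the set $\tau^{-l}(p)$ contains a point of the same $(S,k)$-type as $p_0$.
\end{lemma}

\begin{proof}
Write $\omega_\gamma=\omega_\gamma(0)$, so that $\omega_\gamma i=\chi(i+\gamma)$ for $i\in C$. If $\gamma'\in\Gamma$ and $\tau^j(C+\gamma')\subset C$, then (\ref{tau}) gives
\begin{equation}\label{product}
\omega_{A^j\gamma+\gamma'}=\omega_\gamma\,\omega_{\gamma'}\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
The condition holds for all large $j$. So the finite set $\{\omega_\gamma:\gamma\in\Gamma\}$ is closed under composition, and is a group. Choose a finite set $\Gamma_0\subset\Gamma$ that represents all its elements. Then choose $k_1,k_2\ge1$ and $k_3\ge k$ such that:
\begin{itemize}
\item every translate of $A^{k_1}K$ meets $\Gamma$ (recall that $K$ has interior points);
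\item $\tau^{k_2}(C+\Gamma_0)\subset C$;
\item $\tau^{k_3}(P\cap(p_0+S))\subset C$.
\end{itemize}

Let $\chi(p)=\chi(p_0)=i$. Pick $\gamma\in\Gamma\cap A^{k_1}(K+p)$. By (\ref{fibres}), $p\in\tau^{k_1}(C+\gamma)$. Take $\gamma'\in\Gamma_0$ with $\omega_{\gamma'}=\omega_\gamma^{-1}$ and put $\gamma''=A^{k_2}\gamma+\gamma'$. By (\ref{product}), $\chi(i'+\gamma'')=i'$ for all $i'\in C$. By (\ref{tau}), $\tau^{k_2}(C+\gamma'')=C+\gamma$. Since $\tau$ preserves colours, we conclude that $p=\tau^{k_1+k_2}(i+\gamma'')$.

Let $p_1=p_0+A^{k_3}\gamma''$. If $s\in S$ and $p_0+s\in P$, then
$$
\chi(p_1+s)=\chi\big(\tau^{k_3}(p_0+s)+\gamma''\big)=\chi(p_0+s).
$$
So $p_1$ has the same type as $p_0$. Moreover $\tau^{k_3}p_1=i+\gamma''$. Thus $l=k_1+k_2+k_3$ has the required property.
\end{proof}

Call a function on $\Z^n$ \emph{local} if, for some $(S,k)$, it depends only on the $(S,k)$-type. The local functions form a translation-invariant algebra $\mathcal E$. Let $\mathcal E_P$ consist of those that vanish outside $P$, and let
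$$
\F=\operatorname{span}\{\one_{\J_i}:i\in C\}\subset\mathcal E_P .
$$
For functions supported on $P$, define
$$
\Phi g(p)=g(\tau p),\qquad Lg(p)=\frac1q\sum_{d\in\D}g(Ap+d)\qquad(p\in P),
$$
both extended by zero outside $P$. The operator $\Phi$ preserves $\mathcal E_P$. This follows from (\ref{tau}) and from the identity $\chi(\tau p+s)=\chi(p+As)$, valid whenever $\tau p+s\in P$. Both $\Phi$ and $L$ fix every element of $\F$.

\begin{lemma}\label{local}
\begin{enumerate}[(a)]
\item A local function that vanishes on arbitrarily large balls is identically zero.
\item $L$ preserves $\mathcal E_P$. For $g\in\mathcal E_P$, the functions $L^jg$ converge uniformly to a function $Qg\in\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g\in\mathcal E$ be non-zero. After a translation, $g(p_0)\neq0$ for some $p_0\in P$. Put $i=\chi(p_0)$. By Lemma \ref{return}, $g$ takes the value $g(p_0)$ on $\tau^{-l}(p)=A^lp+\D_l$ for every $p\in\J_i$. Since $\J_i$ is a tiling set, every sufficiently large ball contains one of these sets.

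(b) Let $g$ depend on the $(S,k)$-type. Enlarging $S$, we may assume that
$$
A^{-1}(S+\D-\D)\cap\Z^n\subset S .
$$
Indeed, the integer points of a large ball have this property, for a norm in which $A^{-1}$ is a contraction.

Suppose that $p\in P$, $d\in\D$, $s\in S$ and $Ap+d+s\in P$. Write $Ap+d+s=Ap'+d'$ with $p'\in P$ and $d'\in\D$. This point has colour $\chi(p')$. The vector $p'-p$ lies in $S$, and by (\ref{tau}) it is determined by $d$, $s$ and the class of $p$ modulo $\Gamma$. Hence the type of $Ap+d$ is determined by $d$ and the type of $p$. It follows that every $L^jg$ depends only on the $(S,k)$-type.

We may assume that $g$ is real. Fix a colour $i$ and apply Lemma \ref{return} with $p_0=i$. For $p\in\J_i$, the number $L^lg(p)$ is an average of $q^l$ values of $g$ on $\J_i$, one of which equals $g(p_0)$. So $L^l$ multiplies the oscillation on $\J_i$ by at most $1-q^{-l}$. The same holds with $L^jg$ in place of $g$, and $L$ does not enlarge the convex hull of the range on $\J_i$. Thus $L^jg$ converges uniformly on $\J_i$ to a constant.
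\end{proof}

Fix a translation-invariant mean $\M$ on $\ell^\infty(\Z^n)$. By (\ref{discrete}), the number $\kappa=\#E_x$ is independent of $x\in\mathcal R$, and every invariant mean assigns the value $1/\kappa$ to each $\one_{\J_i}$. The formula
$$
\langle g,h\rangle=\M(g\bar h)
$$
defines an inner product on $\mathcal E$. It is positive definite: by Lemma \ref{local}(a), a non-zero $g\in\mathcal E$ is bounded away from zero on a set of which finitely many translates cover $\Z^n$. Let $\HH$ be the completion of $\mathcal E$, and $\HH_P$ the closure of $\mathcal E_P$. On $\F$ we have
\begin{equation}\label{inner}
\langle f,g\rangle=\frac1\kappa\sum_{i\in C}f(i)\overline{g(i)} .
\end{equation}
The translations $U_vg=g(\,\cdot+v)$, $v\in\Z^n$, act unitarily on $\HH$. For $\gamma\in\Gamma$ the operator $U_\gamma$ preserves $\HH_P$.

\begin{proposition}\label{fixed}
The operator $\Phi$ extends to an isometry of $\HH_P$, and $\Phi U_\gamma=U_{A\gamma}\Phi$ for $\gamma\in\Gamma$. If $h\in\HH_P$ and $\Phi^rh=h$ for some $r\ge1$, then $h\in\F$.
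\end{proposition}

\begin{proof}
For $u\in\ell^\infty(\Z^n)$, let $u_j$ be the function with $u_j(A^jv)=u(v)$ that vanishes outside $A^j\Z^n$. Then $\M_j(u)=q^j\M(u_j)$ is again an invariant mean. Since $P=A^jP\oplus\D_j$, we have $\M(g)=\M_j(L^jg)$ for $g\in\mathcal E_P$. Letting $j\to\infty$ and using Lemma \ref{local}(b), we find
$$
\M(g)=\frac1\kappa\sum_{i\in C}Qg(i).
$$
In particular $\M(Lg)=\M(g)$. As $L(\Phi g\cdot\bar h)=g\,\overline{Lh}$, this gives $\langle\Phi g,h\rangle=\langle g,Lh\rangle$. Since $L\Phi=I$, the operator $\Phi$ is an isometry and $L=\Phi^*$ is a contraction. The commutation relation follows from (\ref{tau}).

If $\Phi^rh=h$, then $L^rh=h$. For any $g\in\mathcal E_P$ we therefore have
$$
\|h-Qg\|=\lim_{j\to\infty}\|L^{rj}(h-g)\|\le\|h-g\|.
$$
Since $\mathcal E_P$ is dense in $\HH_P$ and $\F$ is finite-dimensional, $h\in\F$.
\end{proof}

\section{The decomposition along invariant subspaces}

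Let $\Pi$ be the projection-valued measure on $\T^n$ with $U_v=\int e(\langle\xi,v\rangle)\,d\Pi(\xi)$. For a subgroup $\Lambda\subset\Gamma$, the operator $\Pi_\Lambda=\Pi(\Lambda^\perp)$ is the projection onto the $\Lambda$-invariant vectors. By the mean ergodic theorem it is a strong limit of averages of the $U_\lambda$, $\lambda\in\Lambda$. So it preserves $\HH_P$, and
\begin{equation}\label{PiL}
\Phi\,\Pi_\Lambda=\Pi_{A\Lambda}\Phi\qquad\text{on }\HH_P .
\end{equation}

For $\xi\in\T^n$, let $W(\xi)$ be the real span of $\{v\in\Z^n:\langle\xi,v\rangle=0\text{ in }\R/\Z\}$. For each of the countably many rational subspaces $W\subset\R^n$, put
$$
\Pi_W=\Pi(\{\xi:W(\xi)\supset W\}),\qquad \Pi_W^\circ=\Pi(\{\xi:W(\xi)=W\}).
$$
The projections $\Pi^\circ_W$ are mutually orthogonal and their sum is $I$. If $\Lambda\subset\Gamma$ is any lattice spanning $W$, then, in the strong sense,
$$
\Pi_W=\lim_{j\to\infty}\Pi_{j!\Lambda},\qquad \Pi_W^\circ=\Pi_W\prod_{W'\supsetneq W}(I-\Pi_{W'}).
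$$
Hence these projections preserve $\HH_P$, and (\ref{PiL}) yields
\begin{equation}\label{PiW}
\Phi\,\Pi^\circ_W=\Pi^\circ_{AW}\Phi\qquad\text{on }\HH_P .
\end{equation}
Let $\F_W=\Pi_W^\circ\F$, and let $\mathcal W$ be the set of $W$ with $\F_W\ne\{0\}$.

\begin{proposition}\label{decomp}
The set $\mathcal W$ is finite, each $W\in\mathcal W$ satisfies $AW=W$, and $\F=\bigoplus_{W\in\mathcal W}\F_W$ orthogonally. For every $W\in\mathcal W$ there is a lattice $\Lambda_W\subset\Gamma$ spanning $W$ such that
$$
\mathcal A_W:=\bigoplus_{W'\in\mathcal W,\ W'\supset W}\F_{W'}
$$
is exactly the space of $\Lambda_W$-invariant functions in $\F$.
\end{proposition}

\begin{proof}
Let $f\in\F$ and $h=\Pi_W^\circ f\ne0$. By (\ref{PiW}), $\Pi^\circ_{A^jW}f=\Phi^jh$ has norm $\|h\|$ for all $j\geq0$. By orthogonality, only finitely many of the subspaces $A^jW$ are distinct. So $A^rW=W$ for some $r\ge1$, and $\Phi^rh=h$. Proposition \ref{fixed} gives $h\in\F$. Then $\Pi^\circ_{AW}f=\Phi h=h=\Pi_W^\circ f$, which forces $AW=W$. Thus every $\Pi_W^\circ$ preserves the finite-dimensional space $\F$. This proves the first assertion, and shows that $\mathcal A_W=\Pi_W\F$.

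Let $W\in\mathcal W$ and $\Lambda_j=j!\,(W\cap\Gamma)$. Since $A\Lambda_j\subset\Lambda_j$, we have $\Pi_{\Lambda_j}\le\Pi_{A\Lambda_j}$. For $f\in\F$, (\ref{PiL}) shows that $\Pi_{A\Lambda_j}f=\Phi\Pi_{\Lambda_j}f$ has the same norm as $\Pi_{\Lambda_j}f$. So these two vectors are equal. Hence $\Pi_{\Lambda_j}f$ is fixed by $\Phi$ and belongs to $\F$.

The restrictions of the $\Pi_{\Lambda_j}$ to $\F$ are therefore an increasing sequence of orthogonal projections of $\F$, converging to $\Pi_W|_\F$. The sequence is eventually constant, and we take $\Lambda_W=\Lambda_j$ with $j$ large. Invariance in $\HH$ is the same as pointwise invariance, because the inner product is positive definite on $\mathcal E$.
\end{proof}

The periodic function $\one_P$ belongs to $\F_{\R^n}$. Let $\F_W'$ be the space of $f\in\F_W$ with $\sum_{i\in C}f(i)=0$. By (\ref{inner}), $\bigoplus_W\F'_W$ is the orthogonal complement of $\one_P$ in $\F$. The next lemma says that the tiling equations for $f\in\F_W'$ hold on each coset of $W$ separately.

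\begin{lemma}\label{columns}
Let $f\in\F'_W$, and let $h:\Z^n\to\mathbb C$ satisfy $h(v)=h(v')$ whenever $v-v'\in W$. Then $\one_{E_x}*(hf)=0$ for every $x\in\mathcal R$.
\end{lemma}

\begin{proof}
Put $E=E_x$. For a finite set $E'\subset\Z^n$, write $\widehat{E'}(\xi)=\sum_{v\in E'}e(-\langle\xi,v\rangle)$. Let $\sigma=\langle\Pi(\cdot)f,f\rangle$, so that
$$
\|\one_{E'}*f\|^2=\int|\widehat{E'}|^2\,d\sigma .
$$
We have $f=\sum_if(i)\one_{\J_i}$ with $\sum_if(i)=0$. By (\ref{discrete}) and Lemma \ref{dilation}, $\one_{rE}*f=0$ for all $r=1+j\,\kappa!$, $j\ge0$. Hence $\sigma$-almost every $\xi$ satisfies
$$
W(\xi)=W,\qquad \widehat E(\xi+j\,\kappa!\,\xi)=0\quad(j\ge0).
$$

Fix such a $\xi$. The closure of $\{j\,\kappa!\,\xi:j\ge0\}$ is the annihilator of $\{v\in\Z^n:\langle\xi,\kappa!\,v\rangle=0\}$, and this subgroup lies in $W$. So the closure contains $(W\cap\Z^n)^\perp$. Split $E$ into its non-empty intersections $E_1,\dots,E_t$ with cosets of $W$, and choose $v_j\in E_j$. For all $\eta\in(W\cap\Z^n)^\perp$ we obtain
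$$
0=\widehat E(\xi+\eta)=\sum_{j=1}^t\widehat{E_j}(\xi)\,e(-\langle\eta,v_j\rangle).
$$
The characters $\eta\mapsto e(-\langle\eta,v_j\rangle)$ of this group are distinct. Therefore $\widehat{E_j}(\xi)=0$ for every $j$.

It follows that the local function $\one_{E_j}*f$ has norm zero, so it vanishes identically. Finally,
$$
\one_E*(hf)(w)=\sum_{j=1}^t h(w-v_j)\,(\one_{E_j}*f)(w)=0 .
$$
\end{proof}

For $f\in\F$ and a permutation $g$ of $C$, define $f^g\in\F$ by $f^g(p)=f(g\chi(p))$ for $p\in P$. Then $(f^g)^{g'}=f^{gg'}$, and $f\mapsto f^g$ is unitary by (\ref{inner}). Let $G$ be the group of permutations of $C$ that preserve $\mathcal A_W$ for every $W\in\mathcal W$. Let $N_W$ be the normal subgroup of $G$ that acts trivially on $\mathcal A_W$.

The space $\F_W$ is the orthogonal complement in $\mathcal A_W$ of the sum of the $\mathcal A_{W'}$ with $W'\in\mathcal W$, $W'\supsetneq W$. Hence $G$ preserves $\F_W$ and $\F'_W$.

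\begin{lemma}\label{holonomy}
For all $\gamma\in\Gamma$ and $x\in\mathcal R$, we have $\omega_\gamma(x)\in G$. If also $x'\in\mathcal R$, $W\in\mathcal W$ and $x-x'\in W$, then $\omega_\gamma(x)N_W=\omega_\gamma(x')N_W$.
\end{lemma}

\begin{proof}
Fix $\rho>0$. If $k$ is large and $p\in P$ is within distance $\rho$ of $A^kx$, then $A^{-k}(K+p)$ lies in a neighbourhood of $x$ on which $F_z=F_x$. By (\ref{fibres}), $\tau^kp\in F_x$. So (\ref{tau}) and (\ref{omega}) give
$$
\chi(p+A^k\gamma)=\chi(\tau^kp+\gamma)=\omega_\gamma(x)\chi(p).
$$
Thus, for every $f\in\F$ and all large $k$,
\begin{equation}\label{inflate}
U_{A^k\gamma}f=f^{\omega_\gamma(x)}\quad\text{on the ball of radius $\rho$ about }A^kx .
\end{equation}

Let $f\in\mathcal A_W$ and $f_1=f^{\omega_\gamma(x)}$. The left side of (\ref{inflate}) is $\Lambda_W$-invariant. So for each $\lambda\in\Lambda_W$, the local function $U_\lambda f_1-f_1$ vanishes on arbitrarily large balls. By Lemma \ref{local}(a) it is zero, that is, $f_1\in\mathcal A_W$. This proves that $\omega_\gamma(x)\in G$.

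Now let $x-x'\in W$ and $f_2=f^{\omega_\gamma(x')}$. The function $U_{A^k\gamma}f-f_1$ is $\Lambda_W$-invariant and vanishes on the ball in (\ref{inflate}). The vector $A^kx'-A^kx$ lies in $W$, so its distance to $\Lambda_W$ is at most some $\rho_0$ independent of $k$. Hence the function also vanishes on the ball of radius $\rho-\rho_0$ about $A^kx'$. On that ball it equals $f_2-f_1$ for large $k$, by (\ref{inflate}) at $x'$. As $\rho$ is arbitrary, Lemma \ref{local}(a) gives $f_1=f_2$. So $\omega_\gamma(x)$ and $\omega_\gamma(x')$ act in the same way on $\mathcal A_W$.
\end{proof}

\section{Periodic tilings by self-affine tiles}

Consider
$$
Y=\big\{y\in G^{\Z^n}:\ y(v)N_W=y(v')N_W\ \text{ whenever }W\in\mathcal W,\ v-v'\in W\big\}.
$$
Since each $N_W$ is normal in $G$, this is a closed shift-invariant subgroup of $G^{\Z^n}$. Each $y\in Y$ gives a new colouring of $P$,
$$
\chi_y(p)=y(p)\,\chi(p).
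$$

\begin{lemma}\label{recolour}
For every $y\in Y$ and $i\in C$, the set $\chi_y^{-1}(i)$ is a tiling set for $K$.
\end{lemma}

\begin{proof}
The function $f=\one_{\J_i}-c^{-1}\one_P$ is orthogonal to $\one_P$. So $f=\sum_{W\in\mathcal W}f_W$ with $f_W\in\F'_W$. For $v\in\Z^n$ we have
$$
\one_{\chi_y^{-1}(i)}(v)-c^{-1}\one_P(v)=f^{y(v)}(v)=\sum_{W\in\mathcal W}f_W^{\,y(v)}(v).
$$
Fix $W$ and a basis $b_1,\dots,b_t$ of $\F'_W$. Since $G$ preserves $\F'_W$, we can write
$$
f_W^{\,y(v)}=\sum_{j=1}^t h_j(v)\,b_j .
$$
The coefficients depend only on $y(v)N_W$, because $\F_W'\subset\mathcal A_W$. So each $h_j$ is constant on the cosets of $W$. By Lemma \ref{columns}, convolution with $\one_{E_x}$ annihilates the function $v\mapsto f_W^{\,y(v)}(v)=\sum_jh_j(v)b_j(v)$. Summing over $W$, we get
$$
\one_{E_x}*\one_{\chi_y^{-1}(i)}=c^{-1}\,\one_{E_x}*\one_P=1,\qquad x\in\mathcal R .
$$
The lemma follows from (\ref{disc%
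rete}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Fix $x_0\in K\cap\mathcal R$. For $\gamma\in\Gamma$ and $v\in\Z^n$, put
$$
y_\gamma(v)=\omega_\gamma(x_0+v).
$$
By Lemma \ref{holonomy}, $y_\gamma\in Y$. Every $p\in P$ lies in $F_{x_0+p}$, so (\ref{omega}) gives
\begin{equation}\label{chishift}
\chi(p+\gamma)=y_\gamma(p)\,\chi(p),\qquad p\in P,\ \gamma\in\Gamma .
\end{equation}

Choose a set $R$ of representatives of $\Z^n/\Gamma$. Define $\phi\in G^{\Z^n}$ by $\phi(v+\gamma)=y_\gamma(v)$ for $v\in R$ and $\gamma\in\Gamma$. By (\ref{cocycle}),
\begin{equation}\label{phishift}
\phi(v+\gamma)=y_\gamma(v)\,\phi(v)\qquad\text{for all }v\in\Z^n,\ \gamma\in\Gamma .
\end{equation}
The shift of $y\phi$ by $\gamma$ is thus $y(\,\cdot+\gamma)\,y_\gamma\,\phi$, which belongs to $Y\phi$ whenever $y\in Y$. So the coset $Y\phi$ is $\Gamma$-invariant. By Lemma \ref{coset}, there is $y\in Y$ such that $z=y\phi$ is periodic.

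By (\ref{chishift}) and (\ref{phishift}), the function $p\mapsto\phi(p)^{-1}\chi(p)$ on $P$ is $\Gamma$-invariant. Therefore
$$
\chi_y(p)=z(p)\,\phi(p)^{-1}\chi(p)
$$
is a periodic colouring of $P$. Its $c$ colour classes are periodic, they partition $P$, and by Lemma \ref{recolour} each of them is a tiling set for $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be an integral self-affine tile. Theorem \ref{equiv} provides a non-empty periodic set $P\subset\Z^n$ with $P=AP\oplus\D$. By Theorem \ref{split}, $P$ contains a periodic tiling set for $K$.
\end{proof}

\end{document}
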